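# μ-constant deformations: simultaneous embedded resolution for surfaces, and simultaneous minimal models in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every μ-constant deformation of an isolated surface singularity in $\mathbb C^3$ admits a simultaneous embedded resolution. No non-degeneracy hypothesis and no base change are needed. In particular the Lê–Ramanujam theorem holds for surfaces. In every dimension, we prove that μ-constant deformations admit simultaneous embedded dlt minimal models. The main tool is a mean value inequality for pluricanonical forms in smooth projective families, with constants that depend only on the dimension.

## 1. Introduction

Let $n\ge2$ and $S=(\mathbb C^r,0)$. Let $F(x,s)$ be a holomorphic germ on $\mathbb C^{n+1}\times S$ with $F(0,s)=0$. Put $f_s=F(\cdot,s)$, $V_s=\{f_s=0\}$ and $\mathcal V=\{F=0\}$. Assume that $f_0$ has an isolated critical point at $0$. The family is *μ-constant* if the Milnor number of $f_s$ at $0$ does not depend on $s$.

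Let $\Delta$ be a reduced divisor on a space $Y$ over $S$. We call $(Y,\Delta)$ *relatively snc* at a point if $Y$ has local coordinates $(z,t)$ there, with $t$ coordinates on $S$, in which the components of $\Delta$ are hyperplanes $\{z_i=0\}$. A *simultaneous embedded resolution* is a proper modification $\varphi:\widetilde Y\to\mathbb C^{n+1}\times S$, an isomorphism outside $0\times S$, such that $(\widetilde Y,\varphi^{-1}(\mathcal V)_{\rm red})$ is relatively snc everywhere.

### Previous results

Lê–Ramanujam [LR] and Timourian [Ti] proved that μ-constant families are topologically trivial when $n\ne2$. Their method uses the h-cobordism theorem and does not apply to surfaces. Parusiński [Pa] proved topological triviality for all families $f+sg$, and Abderrahmane [Ab] for Newton non-degenerate families.

Simultaneous resolutions of such families were studied by Teissier [Te]. Laufer [La] obtained a non-embedded weak simultaneous resolution for families of surfaces whose topological type is assumed constant. Extending work of Oka, Leyton-Álvarez, Mourtada and Spivakovsky [LMS] proved that *Newton non-degenerate* μ-constant families admit simultaneous embedded resolutions. They proposed this as an approach to the Lê–Ramanujam problem. Eyral and Oka [EO] treat weighted homogeneous surfaces.

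For arbitrary μ-constant families, the spectrum [Va] and the multiplicity [FP] are known to be constant. Restrictions on semistable models for $n=2$ are given in [Al].

### New results

**Theorem A.** *Let $n=2$. Then $F$ is μ-constant if and only if it admits a simultaneous embedded resolution.*

**Corollary.** *If $n=2$ and $F$ is μ-constant, there is a germ of homeomorphism $\Psi$ of $\mathbb C^3\times S$ over $S$, fixing $0\times S$, with $F(\Psi(x,s))=f_0(x)$.*

Theorem A also gives the constancy of invariants computed from the topology and numerical data of an embedded resolution, such as the local topological zeta function.

**Theorem B.** *Let $F$ be μ-constant, with $n\ge 2$ arbitrary. There is a projective modification $\pi:Y\to\mathbb C^{n+1}\times S$, an isomorphism outside $0\times S$, with $Y$ flat over $S$, such that the following hold for $\Delta=\pi^{-1}(\mathcal V)_{\rm red}$ and all small $s$.*

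1. *$(Y_s,\Delta_s)$ is a dlt minimal model of $(\mathbb C^{n+1},V_s)$: it is a dlt pair and $K_{Y_s}+\Delta_s$ is $\pi_s$-semiample.*
2. *Every stratum $W$ of $\Delta$ is flat over $S$. The map $W\mapsto W_s$ is a bijection onto the strata of $\Delta_s$, and $(Y,\Delta)$ is relatively snc at a general point of $W_s$. Hence the dual complex of $\Delta_s$, with the multiplicities and log discrepancies of its vertices, is independent of $s$.*
3. *For every $m\geq 1$, the colength of the following ideal is independent of $s$:*
$$\{g\in\mathcal O_{\mathbb C^{n+1},0}:\ |g|^{2/m}|f_s|^{-2c}\text{ is locally integrable for all }c<1\}.$$

The case $m=1$ of (3) also follows from [Va]. For $n\ge3$, I do not prove that a smooth simultaneous embedded resolution exists.

To my knowledge Theorems A and B are new, and neither is known to follow from topological triviality. I know of no earlier proof of the Corollary either. However, several results on equisingularity were announced in 2026 in manuscripts I have not seen (see the introduction of [Sa]), so I claim no priority for the Corollary by itself.

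**Method.** We use μ-constancy in one way: the hypersurfaces $\{f_s=y\}$ are smooth for all small $s$ and all small $y\ne0$. Section 3 bounds the $L^{2/m}$ integral of a pluricanonical form at $s=0$ by its mean over nearby $s$, uniformly in $y$. Section 4 lets $y\to0$. The crude form of the bound shows that the special fibre of a minimal model is log canonical, and the sharp form shows that it has no new log canonical centres. For surfaces, only quotients of Du Val deformations remain, and Section 6 resolves them.

## 2. Tools

We use the terminology of [KM, K] and write $A_{Y,\Delta}(E)$ for the log discrepancy. A pair with reduced boundary is dlt if and only if it is lc and every lc centre meets its snc locus. We use the following published results.

**(T1) Strata** [K, 4.16–4.19]. Let $(Y,\Delta)$ be dlt with $\Delta$ reduced. Its lc centres are its *strata*, the irreducible components of intersections of components of $\Delta$. Each stratum $W$ is normal and Cohen–Macaulay (CM). Taking residues gives a dlt pair $(W,\Delta_W)$ whose lc centres are the smaller strata. If $\Theta\geq0$ is $\mathbb Q$-Cartier and $(Y,\Delta+\Theta)$ is lc, then $(W,\Delta_W+\Theta|_W)$ is lc.

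**(T2) Adjunction** [Ka], [K, 4.9]. If $D$ is a normal Cartier divisor, then $(Y,B+D)$ is lc near $D$ if and only if $(D,B|_D)$ is lc. Iterating the forward implication, in its semi-log-canonical form, gives the following. Suppose that $Y$ is CM, $B\ge0$, the $D_i$ are effective Cartier divisors, and $(Y,B+D_1+\dots+D_k)$ is lc. Then the scheme $\bigcap D_i$, if nonempty, is reduced and CM of pure codimension $k$, and the pair induced on it is slc.

**(T3) Models** [OX], [K, 1.34]. Every lc pair has a crepant $\mathbb Q$-factorial dlt blow-up. It can be chosen to be an isomorphism over the snc locus, by starting from a log resolution with that property. A reduced divisor in a smooth variety has an lc modification, on which the log canonical divisor is relatively ample.

**(T4) Linking** [K, 4.40]. Let $(Y,\Delta)$ be dlt and $g:Y\to Z$ proper, with $K_Y+\Delta\sim_{\mathbb Q,g}0$. Let $z\in Z$ be a point, not necessarily closed, with connected fibre. Among the strata whose image contains $z$, the minimal ones all have the same dimension and the same image.

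**(T5) Functorial resolution** [BM, Tem]. Near a compact set, a reduced complex space with a divisor has a log resolution that commutes with smooth morphisms. It is an isomorphism where the space and the divisor are smooth.

An $m$-canonical form $\sigma=u\,(dz)^m$ defines a measure $|\sigma|^{2/m}$, namely $|u|^{2/m}$ times Lebesgue measure. The next lemma is a standard residue computation; compare [BJ].

**Lemma 2.1.** *Let $\phi$ be a holomorphic function and $\sigma$ a meromorphic $m$-canonical form on a manifold. Suppose their zeros and poles lie in an snc divisor $\sum D_i$. Put $N_i=\operatorname{ord}_{D_i}\phi$ and $a_i=1+\frac1m\operatorname{ord}_{D_i}\sigma$. Assume that $a_i\ge0$, that $a_i+N_i>0$, and that no $k+1$ of the divisors with $a_i=0$ meet. Then, for $\chi$ continuous with compact support,*
$$\lim_{\varepsilon\to0^+}\varepsilon^k\int\chi\,|\phi|^{2\varepsilon}|\sigma|^{2/m}=\sum_W\frac{\pi^k}{N_W}\int_W\chi\,|\operatorname{Res}_W\sigma|^{2/m},$$
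*and the right side is finite. Here $W$ runs over the components of the $k$-fold intersections of divisors with $a_i=0$, and $N_W$ is the product of the corresponding $N_i$. In a relatively snc family the convergence is locally uniform in the parameter.*

*Proof.* Locally the integrand is $\prod|z_i|^{2a_i+2\varepsilon N_i-2}$ times a function continuous in $z$, $\varepsilon$ and the parameter. A factor with $a_i>0$ converges in $L^1_{\rm loc}$. For a factor with $a_i=0$, the measure $\varepsilon|z_i|^{2\varepsilon N_i-2}dA$ converges to $(\pi/N_i)\delta_0$. ∎

Given $(Y,\Delta)$ over $(S,o)$, call $z\in Y_o$ a *product point* if the analytic germ of $(Y,\Delta)$ at $z$ is isomorphic over $S$ to the product of a pair with $S$.

**Lemma 2.2.** *Let a finite group act on a relatively snc germ. Suppose it acts trivially on $S$ and preserves each component of the divisor. Then the quotient is a product point.*

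*Proof.* By averaging, choose semi-invariant equations $z_1,\dots,z_k$ of the components. Complete $(z_1,\dots,z_k,t)$ to a coordinate system by functions spanning an invariant subspace. The action is then linear in $z$ and trivial on $t$. ∎

## 3. A mean value inequality for pluricanonical forms

For $\Lambda>1$, let $M_\Lambda(h)$ be the mean of $h$ over $\{1/\Lambda<|t|<1\}$ with respect to $|t|^{-2}dA$.

**Theorem 3.1.** *Let $\mathcal X\to D$ be a smooth projective family of connected $n$-folds over a neighbourhood of the closed unit disc. Let $\sigma\in H^0(\mathcal X,mK_{\mathcal X/D})$ and $h(t)=\int_{\mathcal X_t}|\sigma_t|^{2/m}$.*

*(a) There is $C=C(n)$ such that $h(t_0)\le C\,M_2(h)$ for $|t_0|\le1/4$.*

*(b) For every $\eta>0$ there is $\Lambda=\Lambda(n,\eta)$ such that $h(0)\le(1+\eta)M_\Lambda(h)$.*

The proof uses the cyclic cover construction of Viehweg and Zuo [VZ]. Related curvature inequalities for iterated Kodaira–Spencer classes appear in [TY, DLSZ].

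*Proof.* **Step 1: bounded sections of Hodge bundles.** Assume $\sigma\ne0$ and put $L=K_{\mathcal X/D}$. Resolve a component of the cyclic cover defined by $\sigma$. After shrinking $D$ slightly, we get a generically finite projective map $\psi:\mathcal X'\to\mathcal X$ from a manifold, and a section $\tau$ of $\psi^*L$ with $\tau^m=\psi^*\sigma$. The family $\mathcal X'\to D$ is smooth outside a finite set $B$. Fix a Kähler form on $\mathcal X'$ in a relatively ample class.

Over $D\setminus B$, consider the Hodge bundles of the primitive $n$-th cohomology of $\mathcal X'_t$, with the Hodge metric. Let $\theta$ be their Higgs field evaluated on $\partial_t$. The section $\tau$ defines a holomorphic $n$-form $\omega_0$ on each $\mathcal X'_t$. Put
$$\omega_q=\theta^q\omega_0,\qquad h_q=|\omega_q|^2 .$$
Then $h_{n+1}=0$, and $h_0$ is a positive constant multiple of $h$.

*We claim that each $h_q$ is bounded near $B$.* This is where the smoothness of $\mathcal X\to D$ is used. Consider the exact sequences
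$$0\to\Omega^{p-1}_{\mathcal X/D}\xrightarrow{\,dt\wedge\,}\Omega^p_{\mathcal X}\to\Omega^p_{\mathcal X/D}\to0,$$
twisted by $L^{-1}$. The operation $\tau\cdot\psi^*$ maps them to the corresponding untwisted sequences on $\mathcal X'$, so it commutes with the connecting maps on fibres. On $\mathcal X'_t$ the connecting map is $\theta$. On $\mathcal X_t$ it is cup product with the Kodaira–Spencer class.

Let $\xi$ be a smooth lift of $\partial_t$ to all of $\mathcal X$. Let $\alpha_0$ be a smooth section of $\Omega^n_{\mathcal X}\otimes L^{-1}$ restricting to $1$ on each fibre. Let $\alpha_q$ be its $q$-fold contraction with $\bar\partial\xi$. Up to sign, $\omega_q(t)$ is the Dolbeault class of $(\tau\cdot\psi^*\alpha_q)|_{\mathcal X'_t}$.

The form $\tau\cdot\psi^*\alpha_q$ is smooth on all of $\mathcal X'$, and the smooth fibres have constant volume. So these restrictions have bounded $L^2$ norm. The Hodge norm is the $L^2$ norm of the harmonic representative, which is no larger. This proves the claim.

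**Step 2: a subharmonic function.** Griffiths' curvature formula [Sch, §7] says that a holomorphic section $e$ of the sum of the Hodge bundles satisfies
$$\partial_t\partial_{\bar t}|e|^2=|\nabla' e|^2+|\theta^*e|^2-|\theta e|^2,\tag{1}$$
where $\nabla'$ is the $(1,0)$ part of the Chern connection. By Cauchy–Schwarz, $\partial_t\partial_{\bar t}\log|e|^2\ge-|\theta e|^2/|e|^2$.

For $\delta>0$ and $0<R<1$, take $e=\sum_q(R^2/\delta)^{q/2}\omega_q$. Then $|\theta e|^2\le\delta R^{-2}|e|^2$. Hence $\exp(\delta|t|^2/R^2)\,|e|^2$ is subharmonic off $B$. It is bounded near $B$, so it extends subharmonically.

Put $g_q=|t|^{2q}h_q$. The Poisson inequality and the continuity of $h$ give, for $|t_0|<R$,
$$h_0(t_0)\le \exp(\delta)\,\frac{R+|t_0|}{R-|t_0|}\sum_{q=0}^n\delta^{-q}\operatorname*{mean}_{|t|=R}g_q .\tag{2}$$

**Step 3: removing the terms with $q\geq 1$.** Use the coordinate $w=\log t$, and put $\vartheta=t\theta$ and $e_q=t^q\omega_q$. Then $\vartheta e_q=e_{q+1}$ and $|e_q|^2=g_q$. For $q\ge1$, formula (1) and the identity $g_q=\langle\vartheta^*e_q,e_{q-1}\rangle$ give
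$$\partial_w\partial_{\bar w}g_q\ge|\vartheta^*e_q|^2-g_{q+1},\qquad g_q\le|\vartheta^*e_q|\,g_{q-1}^{1/2}.$$
The first inequality holds across $B\setminus\{0\}$ in the sense of distributions. Indeed $g_q+C|w|^2$ is locally bounded and subharmonic off $B$ for large $C$, so its Laplacian is a positive measure.

Choose a nonzero $\chi_0\in C_c^\infty((-1,0))$ with $0\le\chi_0\le1$, and put $\chi=\chi_0(\log|t|/\log\Lambda)$. For $1\le q\le n$,
$$|\partial_w\partial_{\bar w}\chi^{2q+2}|\le\kappa\chi^{2q},\qquad\text{where }\kappa=C(n,\chi_0)/(\log\Lambda)^2.$$
Put $I_0=M_\Lambda(h_0)$ and $I_q=M_\Lambda(\chi^{2q}g_q)$. Cauchy–Schwarz and integration by parts give
$$I_q^2\le I_{q-1}\,M_\Lambda\big(\chi^{2q+2}|\vartheta^*e_q|^2\big)\le I_{q-1}(\kappa I_q+I_{q+1}).$$
Since $I_{n+1}=0$, descending induction gives $I_q\le(n-q+1)\kappa I_{q-1}$. Thus $I_q\le(n\kappa)^qI_0$.

Multiply (2) by $\chi(R)^{2n}$ and average over $\log R$. For $|t_0|<1/\Lambda$ we obtain
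$$\Big(\int\chi_0^{2n}\Big)h(t_0)\le \exp(\delta)\,\frac{1+\Lambda|t_0|}{1-\Lambda|t_0|}\sum_{q=0}^n\Big(\frac{n\kappa}{\delta}\Big)^qM_\Lambda(h).$$
For (a), take $\Lambda=2$ and $\delta=1$. For (b), take $t_0=0$, choose $\int\chi_0^{2n}$ close to $1$, then $\delta$ small, and then $\Lambda$ large. ∎

## 4. Minimal models along a smooth discriminant

This section is algebraic.

**Theorem 4.1.** *Let $S$ be a smooth variety and $U\subset\mathbb A^1_y\times S$ an open set containing $0\times S$. Let $p:Y\to U$ be projective and surjective with connected fibres, and smooth over $\{y\ne0\}$. Put $\Delta=\operatorname{div}(y)_{\rm red}$. Assume that $Y$ is $\mathbb Q$-factorial, $(Y,\Delta)$ is dlt, and $K_Y+\Delta$ is $p$-semiample.*

*Then $Y\to S$ is flat, and $(Y_o,\Delta_o)$ is dlt for every $o\in S$. Its strata are exactly the irreducible components of the sets $W\cap Y_o$, where $W$ is a stratum of $\Delta$. Each of them meets the relatively snc locus of $(Y,\Delta)$.*

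*Proof.* Shrink around $(0,o)$ so that $U$ is affine and $t=(t_1,\dots,t_r)$ are étale coordinates on $S$ vanishing only at $o$. Put $H_j=\operatorname{div}_Y(t_j)$. Throughout, $m$ is sufficiently divisible.

Fix a small $\rho>0$. For $\sigma\in H^0(Y,m(K_Y+\Delta))$, let $\sigma_t$ be the restriction of $\sigma/(dt)^m$ to $Y_t\setminus\Delta$. For $t$ near $o$, define
$$\zeta(\varepsilon,t)=\int_{Y_t\cap\{0<|y|<\rho\}}|y|^{2\varepsilon}|\sigma_t|^{2/m}=\int_{0<|y|<\rho}|y|^{2\varepsilon}h(y,t)\,dA(y).$$
Here $h(y,t)$ is the integral of $|\sigma/(dy\wedge dt)^m|^{2/m}$ over $p^{-1}(y,t)$.

For each $y\neq0$, Theorem 3.1 applies to $h(y,\cdot)$ on any small disc in $S$, with constants independent of $y$. Integrating in $y$, we see that **$\zeta(\varepsilon,\cdot)$ satisfies both inequalities of Theorem 3.1 on every small disc.**

### Step 1: $(Y,\Delta+\sum H_j)$ is lc near $Y_o$

Let $\sigma\neq 0$. For a divisor $E$ over $Y$, the number $a$ of Lemma 2.1 is
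$$a(E)=A_{Y,\Delta}(E)+\tfrac1m\operatorname{ord}_E(\sigma)\ge0,$$
where the order is now taken as a section of the line bundle $m(K_Y+\Delta)$. If $a(E)=0$, the centre of $E$ lies in $\Delta$, so $\operatorname{ord}_Ey>0$.

A log resolution of $(Y,\Delta+\operatorname{div}\sigma)$ is relatively snc over a dense open set $S^\circ\subset S$. The local form of the integrand shows that $\zeta(\varepsilon,\cdot)$ is locally bounded on $S^\circ$.

Choose a line through $o$, in the coordinates $t$, that meets $S^\circ$ arbitrarily near $o$. A small closed annulus around $o$ in this line lies in $S^\circ$, and so do its small translates. Theorem 3.1(a) on the translated discs shows that $\zeta(\varepsilon,\cdot)$ is bounded on a full neighbourhood of $o$. Consequently
$$|y|^{2\varepsilon}\,|t_1\cdots t_r|^{2\varepsilon-2}\,|\sigma|^{2/m}$$
is integrable near $p^{-1}(0,o)$ for every $\varepsilon>0$.

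Let $E$ be a divisor over $Y$ whose centre meets this fibre. By semiampleness we can choose $\sigma$ with $\operatorname{ord}_E\sigma=0$. Integrability along $E$ gives
$$A_{Y,\Delta}(E)+\varepsilon\operatorname{ord}_Ey>(1-\varepsilon)\operatorname{ord}_E(t_1\cdots t_r).$$
Letting $\varepsilon\to0$ proves the assertion along $y=0$. Elsewhere it follows from smoothness.

### Step 2: the strata of $\Delta$ specialize well

The variety $Y$ is klt, hence CM. By (T2), $Y_o$ is reduced and CM of pure codimension $r$. Thus $Y\to S$ is flat along $Y_o$.

Let $z\in Y_o$, and let $E_1,\dots,E_k$ be the components of $\Delta$ through $z$. Combine the index-one covers of $K_Y,E_1,\dots,E_k$. This gives a finite Galois cover $Y^\sharp$ of a Zariski neighbourhood of $z$, étale over the smooth locus. The variety $Y^\sharp$ is klt and Gorenstein, $E_i$ pulls back to a principal divisor $\{x_i=0\}$, and the pull-back of the pair in Step 1 is lc [KM, 5.20].

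By (T2), any subcollection of $x_1,\dots,x_k,t_1,\dots,t_r$ cuts out a reduced scheme of the expected codimension. In particular this holds for
$$T=\{x_1=\dots=x_k=t_1=\dots=t_r=0\}\subset Y^\sharp.\tag{3}$$
At a smooth point of $T$, these functions are part of a coordinate system on $Y^\sharp$. By Lemma 2.2, the image of such a point is a product point.

Now let $W$ be a stratum of codimension $k$ and $Q$ a component of $W\cap Y_o$. By the above, $Q$ has codimension $k$ in $Y_o$, it lies in no further component of $\Delta$, and its general point is a product point. Near such a point $W=Q\times S$. Since $(Y,\Delta)$ is snc at a general point of $W$, it is relatively snc at a general point of $Q$. We call these subvarieties $Q$ the *inherited centres*.

It follows that $Y_o$ is regular in codimension one, hence normal. By (T2), $(Y_o,\Delta_o)$ is lc. Its lc centres that meet the relatively snc locus are exactly the inherited centres. It remains to prove that it has no others.

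We may assume $r=1$. To see this, take a log resolution of $(Y,\Delta)$ that is an isomorphism over the snc locus. Choose the coordinates so that this resolution is relatively snc over the punctured curve $\{t_2=\dots=t_r=0\}\setminus\{o\}$, and restrict to that curve. The restricted pair is normal, and it is dlt away from $Y_o$. By (T2) it stays lc after adding $Y_o$, so none of its lc centres lies in $Y_o$. It is therefore dlt, with the same special fibre and the same inherited centres. We will not use $\mathbb Q$-factoriality again in this proof.

### Step 3: a form adapted to a hypothetical new centre

Suppose some lc centre of $(Y_o,\Delta_o)$ is not inherited. Let $\beta:(Y',\Delta')\to(Y_o,\Delta_o)$ be a dlt blow-up as in (T3). Choose a minimal stratum $W'$ of $\Delta'$ that maps into this centre, and let $k\geq1$ be its codimension in $Y'$.

Let $g:Y\to Z$ be the contraction over $U$ defined by $K_Y+\Delta$. Choose a closed point $z\in g\beta(W')$ and put $\Phi=g^{-1}(z)\subset Y_o$. We record three facts.

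(i) *Every stratum of $\Delta'$ whose image meets $\Phi$ has codimension at most $k$.* This is (T4) for $g\beta$, since $W'$ contains no smaller stratum.

(ii) *Every stratum of $\Delta$ that meets $\Phi$ has codimension at most $k$.* Apply (i) to the strict transforms of its inherited centres.

(iii) *No lc centre $C$ of $(Y_o,\Delta_o)$ that meets $\Phi$ is strictly contained in an inherited centre $Q$ of codimension $k$.* Otherwise, by (i), the strict transform of $Q$ is minimal among the strata of $\Delta'$ whose image contains $C$. Another such minimal stratum has image exactly $C$. Applying (T4) to $\beta$ at the generic point of $C$ gives $Q=C$, a contradiction.

The divisor $K_Y+\Delta$ is pulled back from an ample $\mathbb Q$-divisor on $Z$. So for suitable $m$ there is a section $\sigma$ with these properties:

- it is nowhere zero on $\Phi$;
- it vanishes on every stratum of $\Delta$ that is disjoint from $\Phi$;
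- it vanishes on every lc centre of $(Y_o,\Delta_o)$ that is disjoint from $\Phi$.

### Step 4: the leading pole for $t\neq o$

Take a log resolution of $(Y,\Delta+\operatorname{div}\sigma)$ that is an isomorphism where $(Y,\Delta)$ is snc and $\sigma\ne0$. Since the pair is dlt, the centre of every divisor with $a(E)=0$ meets this open set. Hence the components of intersections of divisors with $a_i=0$ are the strict transforms of the strata on which $\sigma\not\equiv0$. By (ii), these have codimension at most $k$.

Lemma 2.1 now gives, locally uniformly for small $t\ne o$,
$$\lim_{\varepsilon\to0}\varepsilon^k\zeta(\varepsilon,t)=c(t):=\sum_{\operatorname{codim}W=k}\frac{\pi^k}{N_W}\int_{W_t}|\operatorname{Res}_{W_t}\sigma_t|^{2/m}.\tag{4}$$
Define $c_o$ by the same formula at $t=o$, integrating over the relatively snc part of $W_o$. We claim that $c_o<\infty$ and that, for small $R$,
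$$\lim_{\delta\to0}\delta\int_{|t|<R}|t|^{2\delta-2}c(t)\,dA=\pi c_o.\tag{5}$$

Fix a stratum $W$ of codimension $k$ with $\sigma|_W\not\equiv0$. The pair $(W,\Delta_W+W_o)$ is lc by (T1). Let $C$ be one of its lc centres with $\sigma|_C\not\equiv0$. We show that $C$ is a component of $W_o$.

First, $C\subset W_o$. Otherwise $C$ would be a stratum of codimension greater than $k$, and $\sigma$ vanishes on those.

Next, $C$ is an lc centre of $(Y_o,\Delta_o)$. If not, work near the generic point of $C$, and choose a Cartier divisor $D\supset C$ on $Y$ containing no lc centre of $(Y_o,\Delta_o)$. Then $(Y_o,\Delta_o+\epsilon D|_{Y_o})$ is lc for small $\epsilon>0$. By (T2) and (T1), so is $(W,\Delta_W+W_o+\epsilon D|_W)$. This is impossible, since $C\subset D$ is already an lc centre for $\epsilon=0$.

By the choice of $\sigma$, the centre $C$ meets $\Phi$. By (iii), it is a component of $W_o$.

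Thus, for the form $t^{-m}\operatorname{Res}_W\sigma$, the only divisors over $W$ with $a=0$ are components of $W_o$. The function $t$ has order $1$ along each of them. No two of them meet on a log resolution, since blowing up their intersection would give another divisor with $a=0$. Apply Lemma 2.1 on that resolution, with $\phi=t$ and with $1$ in place of $k$. Summing over $W$ proves the claim.

### Step 5: the contradiction

Apply Lemma 2.1 on the open subset of $Y'$ where the pair is snc, $\sigma\ne0$, and at most $k$ components meet. Exhaust this subset by cutoff functions. The inherited centres of codimension $k$ contribute $c_o$. The stratum $W'$ is not the strict transform of any of them, and $\sigma\not\equiv0$ on it, so it contributes a further positive amount. Hence
$$\liminf_{\varepsilon\to0}\varepsilon^k\zeta(\varepsilon,o)>c_o.\tag{6}$$

Given $\eta>0$, take $\Lambda$ from Theorem 3.1(b). Let $m_j$ be the mean of $c$ over $\{R\Lambda^{-j-1}<|t|<R\Lambda^{-j}\}$ with respect to $|t|^{-2}dA$. Splitting the integral in (5) into these annuli shows that $\liminf_j m_j\le c_o$.

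Apply Theorem 3.1(b) to $\zeta(\varepsilon,\cdot)$ on the disc of radius $R\Lambda^{-j}$, and use (4). For every $j$ this gives
$$\limsup_{\varepsilon\to0}\varepsilon^k\zeta(\varepsilon,o)\le(1+\eta)\,m_j .$$
So the left side is at most $(1+\eta)c_o$ for every $\eta>0$, contradicting (6).

All lc centres of $(Y_o,\Delta_o)$ are therefore inherited. They meet the snc locus, so the pair is dlt. ∎

## 5. Proof of Theorem B

**Reduction to an algebraic family.** Let $\mu\geq1$ be the Milnor number, $\mathfrak m=(x_1,\dots,x_{n+1})$ and $J=(\partial F/\partial x_i)_i$. The algebra $\mathcal O/J$ is free of rank $\mu$ over $\mathcal O_S$. By μ-constancy it is supported on $0\times S$, so the origin is the only critical point of $f_s$ in a fixed ball. Each fibre is killed by $\mathfrak m^\mu$, and $S$ is reduced. Hence
$$\mathfrak m^\mu\subset J.\tag{7}$$

By Tougeron's implicit function theorem [To, III.3], adding an element of $\mathfrak mJ^2$ to $F$ amounts to a coordinate change over $S$ fixing $0\times S$. Put $d=2\mu+n+2$. We may thus replace $F$ by its terms of degree less than $d$ in $x$, plus a general form of degree $d$. By Bertini's theorem, the projective closure of $V_0$ is then smooth away from the origin.

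The polynomials of degree at most $d$ that vanish at $0$ and have Milnor number $\mu$ there form a locally closed algebraic set. Our family gives a homomorphism from the coordinate ring of an affine open subset of this set to $\mathbb C\{s\}$. By Popescu's theorem [Po], $\mathbb C\{s\}$ is a filtered colimit of smooth $\mathbb C$-algebras, so the homomorphism factors through one of them.

Thus $F$ is pulled back from an algebraic μ-constant family over a smooth affine variety. We work with that family, again call its base $(S,o)$, and pull back at the end. After shrinking $S$, (7) holds along $0\times S$.

**Compactification.** Let
$$X=\{x_0^dF(x/x_0,s)=y\,x_0^d\}\subset\mathbb P^{n+1}\times U,$$
where $U$ is a small affine neighbourhood of $(0,o)$ in $\mathbb A^1\times S$. The fibre over $(0,o)$ is singular only at $x=0$. Near that point, the critical locus of $X\to U$ is $\{x=0\}$. By properness, after shrinking $U$ and $S$, the map $X\to U$ is smooth outside $\{x=0\}\cong S$. In particular it is smooth over $y\ne0$.

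The variety $X$ is smooth. Near $\{x=0\}$ it is identified with $\mathbb C^{n+1}\times S$, with $y=F$. We may assume $\omega_X\cong\mathcal O(d-n-2)=\mathcal O(2\mu)$.

By (T3), take the lc modification of $(X,\{y=0\})$ followed by a $\mathbb Q$-factorial dlt blow-up. We get $\pi:(Y,\Delta)\to X$, an isomorphism outside $\{x=0\}$, with $\Delta=\operatorname{div}(y)_{\rm red}$ and $K_Y+\Delta$ $\pi$-semiample. Write
$$K_Y+\Delta=\pi^*(K_X+\operatorname{div}y)-G,\qquad G=\sum_{E\text{ exceptional}}\big(\operatorname{ord}_EF-A_X(E)\big)E .$$

**Semiampleness over $U$.** Up to sign, the form $(\partial_{x_i}F/F)\,dx\wedge dt$ is the wedge of $dF/F$ with a holomorphic form. So it has at most a simple pole along $E$. Together with (7), this gives
$$\operatorname{ord}_EF-A_X(E)\le\operatorname{ord}_EJ\le\mu\operatorname{ord}_E\mathfrak m.$$

Hence the ideal $\mathfrak a_m=\pi_*\mathcal O_Y(-mG)$ contains $\mathfrak m^{m\mu}$. The polynomials in $\mathfrak a_m$ of degree at most $2m\mu$ in $x$ therefore generate $\mathfrak a_m\otimes\mathcal O(2m\mu)$ on all of $X$. For divisible $m$, the ideal $\mathfrak a_m$ generates $\mathcal O_Y(-mG)$. So $K_Y+\Delta$ is semiample over $U$.

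**Parts (1) and (2).** Theorem 4.1 now applies and gives (1).

A stratum $W$ is CM and equidimensional over $S$, hence flat. Its fibres are generically reduced and CM, hence reduced. The components of a fibre $W_s$ are normal by (T1). They are disjoint: an intersection of two of them would contain a stratum of $\Delta_s$, and $W_s$ is smooth at a general point of any stratum it contains.

So $W\to S$ is proper and flat with normal fibres. Over a small analytic neighbourhood of $o$, it splits into pieces with irreducible fibres. This gives (2).

**Part (3).** Fix any $m\ge1$. The pair $(Y,\Delta-\epsilon\operatorname{div}y)$ is klt, and $K_Y+\Delta$ is $\pi$-nef. Kawamata–Viehweg vanishing [KMM, 1-2-5] gives $R^i\pi_*\mathcal O_Y(-mG)=0$ for $i>0$.

The sheaf $\mathcal O_Y(-mG)$ is CM [KM, 5.25]. It is therefore flat over $S$ and restricts to $\mathcal O_{Y_s}(-mG_s)$. The Koszul complex of local coordinates at $s$ gives
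$$\mathfrak a_m\otimes\mathbb C(s)\cong\pi_{s*}\mathcal O_{Y_s}(-mG_s)\subset\mathcal O_{X_s}.$$
Since $(Y_s,\Delta_s)$ is lc and $Y_s$ is smooth outside $\Delta_s$, this is the ideal in (3). The injectivity shows that the finite $\mathcal O_S$-module $\mathcal O_X/\mathfrak a_m$ is flat. So the colength is constant.

All these properties are preserved by pull-back to the original smooth germ. ∎

## 6. Proof of Theorem A

Let $n=2$ and let $F$ be μ-constant. Simultaneous embedded resolutions pull back, so we may use the algebraic family and the model $(Y,\Delta)$ of Section 5. We work analytically near the compact set $\pi^{-1}(0,o)$.

Say that a point of the special fibre has *type $\ell\geq1$* if the germ of the pair there is isomorphic over $S$ to $(\mathcal T,\{u=0\})/\Gamma$, where:

- $(u,t):\mathcal T\to(\mathbb C,0)\times S$ is a deformation of a Du Val singularity with Milnor number $\ell$;
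- its fibres over $u\ne0$ are smooth;
- $\Gamma$ is a finite group acting on the germ $\mathcal T$, fixing $t$ and multiplying $u$ by a character.

By Lemma 2.2, all other nearby points of the special fibre are product points.

**Lemma 6.1.** *Every point of $Y_o$ is a product point or has type $\ell$ for some $\ell$.*

*Proof.* Points outside $\Delta$ are product points. At a point on $k\geq1$ components of $\Delta$, take the cover $Y^\sharp$ and the scheme $T$ of (3). Then $\dim T=3-k\le2$.

The fibre $Y^\sharp_o$ is CM, and it is étale over the relatively snc part of $Y_o$. So it is normal, and étale over $Y_o$ in codimension one. The lc centres of the pulled-back pair map onto lc centres of $(Y_o,\Delta_o)$. By Theorem 4.1, the pulled-back pair is therefore dlt and has no stratum of codimension greater than $k$.

By (T1), $T$ is normal and klt. It is also Gorenstein, so it is smooth or Du Val at a chosen preimage of our point. In the smooth case we have a product point.

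In the Du Val case $k=1$. Multiply $x_1$ by a unit to obtain a function $u$ with $u^N=y$. Let $\mathcal T$ be the germ of $Y^\sharp$, and let $\Gamma$ be the stabilizer of the point in the Galois group. Where $u\ne0$, the cover is étale and $(y,t)$ is smooth, so $(u,t)$ is smooth. ∎

**Lemma 6.2.** *Let $z$ have type $\ell$. The non-smooth locus of $(u,t)$ is a section over $S$. There is a projective modification of the germ at $z$, an isomorphism outside the image of this section, with the following property. With the reduced preimage of $\Delta$ as divisor, every point over $z$ is a product point or has type less than $\ell$.*

*Proof.* **Normal form.** Write the Du Val singularity as $T=\mathbb C^2/G_0$. The action of $\Gamma$ on $T$ lifts to a finite group acting on $(\mathbb C^2,0)$, which we linearize. Then $\Gamma$ commutes with the $\mathbb C^*$-action on $T$.

We use equivariant versality ([Ri], [Sl, §2]). For a finite group, this is the usual analytic proof of versality with the vector fields averaged over the group. It gives
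$$\mathcal T=\Big\{P(\mathbf z)+\sum_j a_j(u,t)\,e_j(\mathbf z)=0\Big\}\subset\mathbb C^3\times\mathbb C\times S.$$
Here $P$ is weighted homogeneous with weights $\mathbf w=(w_1,w_2,w_3)$, and the $e_j$ form a homogeneous basis of its Jacobian algebra. The group $\Gamma$ acts linearly on $\mathbf z$ and preserves the grading. Put $d_j=\deg P-\deg e_j>0$.

By Brieskorn's theorem [Sl, §§6, 8], the versal base is the quotient of the Cartan algebra $\mathfrak h$ by the Weyl group. Its coordinates are basic invariants whose degrees are proportional to the $d_j$. The singularities of the fibre over $\xi\in\mathfrak h$ correspond to the irreducible components of the system of roots that vanish at $\xi$.

**Choice of weights.** The map $(a_j)$ avoids the discriminant when $u\ne0$. So after a substitution $u=\lambda^M$, it lifts to a holomorphic map $\xi(\lambda,t)$ into $\mathfrak h$. Each root, evaluated on $\xi$, vanishes at the origin and vanishes only on $\lambda=0$. It is therefore a positive power of $\lambda$ times a unit.

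Since the roots span $\mathfrak h^*$, we get $\xi=\lambda^e\xi'$ with $e\ge1$ and $\xi'(0,o)\ne0$. In particular $a_j(0,t)=0$, so the non-smooth locus is $\{\mathbf z=u=0\}$. By homogeneity, there are positive integers $\alpha,\gamma$ such that the functions
$$b_j(v,t)=v^{-\alpha d_j}a_j(v^\gamma,t)$$
are holomorphic and do not all vanish at $(0,o)$.

**The blow-up.** Blow up the section with weights $(\alpha\mathbf w,\gamma)$, by setting $z_i=v^{\alpha w_i}z_i'$ and $u=v^\gamma u'$. This is $\Gamma$-equivariant. The strict transform of $\mathcal T$, divided by $\Gamma$, is the quotient by $\Gamma\times\mathbb C^*$ of
$$\Big\{P(\mathbf z')+\sum_jv^{-\alpha d_j}a_j(v^\gamma u',t)\,e_j(\mathbf z')=0,\quad(\mathbf z',u')\ne0\Big\}.$$
The group $\mathbb C^*$ acts on $(\mathbf z',u',v)$ with weights $(\alpha\mathbf w,\gamma,-1)$, and the divisor is $\{u'v=0\}$. Locally, the quotient is a slice divided by a finite stabilizer. Consider a point with $v=0$ and $t=o$.

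If $u'\ne0$, use the slice $u'=1$. It is the family $P+\sum b_j(v,t)e_j=0$, with divisor $\{v=0\}$, and its fibres over $v\ne0$ are smooth. Since $b(0,o)\ne0$, the singularities of its central fibre come from a root system of rank less than $\ell$. The stabilizer multiplies $v$ by a character. So the point is a product point or has type less than $\ell$.

If $u'=0$, note that the coefficients of the $e_j$ are divisible by $u'$. Hence $P(\mathbf z')=0$ with $\mathbf z'\ne0$. At this point $dP$ is nonzero and kills the Euler vector. Slice by an affine hyperplane in $\mathbb C^3$ that is transverse to the Euler vector and invariant under the stabilizer. The slice is smooth, and $(u',v,t)$ is part of a coordinate system on it. By Lemma 2.2, the point is a product point. ∎

**Construction of the resolution.** The non-product points of the special fibre form a closed discrete subset of a compact set, so there are finitely many. Apply Lemma 6.2 at each of them. After shrinking $S$, these local modifications glue with the identity elsewhere. Their centres lie over $0\times S$, because elsewhere the covers are étale and $(u,t)$ is smooth.

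Repeat this procedure. The types decrease, so after finitely many steps every point of the special fibre is a product point.

Now apply the functorial log resolution (T5). Near each point of the special fibre, it is the product of $S$ with a log resolution of the fibre. It is therefore relatively snc. It is an isomorphism outside the preimage of $0\times S$, where the space and the divisor are already smooth. The composite $\varphi:\widetilde Y\to\mathbb C^3\times S$ is a simultaneous embedded resolution.

**The Corollary and the converse.** Let $\varphi$ be any simultaneous embedded resolution. Since $V_0$ is singular, its exceptional locus is a nonempty union of components of the relatively snc divisor. These components dominate $S$, so the exceptional locus equals $\varphi^{-1}(0\times S)$.

Near each point of $\varphi^{-1}(0,0)$, absorb a unit to obtain coordinates $(z,t)$ in which $F\circ\varphi$ is a monomial in $z$. The real coordinate vector fields of $S$ then have local lifts that annihilate $F\circ\varphi$ and are tangent to every component of the divisor. Glue these lifts by a partition of unity.

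Their flows trivialize $\widetilde Y$ over $S$ near the compact set $\varphi^{-1}(0,0)$, preserving $F\circ\varphi$ and the exceptional locus. Since $\varphi$ is proper, the trivialization descends to the homeomorphism $\Psi$ of the Corollary. The Milnor number is a topological invariant, so the existence of $\varphi$ implies μ-constancy, as already observed in [LMS]. ∎
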